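# Arithmeticity is undecidable in SL(n,ℤ) for n ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Graaf, Detinko and Flannery proved that one can decide whether a finitely generated subgroup of a solvable algebraic $\mathbb Q$-group is arithmetic, and suggested that this is undecidable for $\mathrm{SL}_n$. We prove that it is undecidable for $\mathrm{SL}_n$ for every $n\ge4$, and for every $\mathbb Q$-simple group of $\mathbb Q$-rank at least $3$. This holds even for profinitely dense subgroups with all generators but one fixed. It is also undecidable whether given matrices generate $\mathrm{SL}_n(\mathbb Z)$ for $n\geq 4$. In the positive direction, we extend their theorem to solvable extensions. Together these results settle the problem for all connected groups whose semisimple quotient is split and simple of rank other than $2$.

## 1. Introduction

Let $G\le \mathrm{GL}_n$ be an algebraic group defined over $\mathbb Q$. A subgroup of $G_{\mathbb Q}$ is *arithmetic* if it is commensurable with $G_{\mathbb Z}$. We study the following problem.

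> **AT$(G)$.** Given a finite subset of $G_{\mathbb Q}$, decide whether it generates an arithmetic subgroup of $G$.

### Previous results

De Graaf, Detinko and Flannery [GDF] proved that AT$(G)$ is decidable when $G$ is solvable. They remarked that it seems to be undecidable for $G=\mathrm{SL}_n$. The question for $\mathrm{SL}_n(\mathbb Z)$ is recorded as open in [DF, §4]. Detinko, Flannery and Hulpke [DFH1, DFH2] have given algorithms concerning Zariski density, congruence quotients, and the smallest arithmetic group containing a given dense subgroup. These data do not determine whether the subgroup has finite index.

On the negative side, Mihailova [Mih] showed that membership in finitely generated subgroups of $F_2\times F_2$ is undecidable. Miller [Mil] showed that generation of a product of two free groups of large enough rank is undecidable. The same construction shows that AT$(\mathrm{SL}_2\times \mathrm{SL}_2)$ is undecidable. It does not settle AT$(\mathrm{SL}_n)$, because a copy of $F_2\times F_2$ in $\mathrm{SL}_n(\mathbb Z)$ is never Zariski dense.

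Recent undecidability results for integer matrix groups concern other properties, such as torsion-freeness [TF] and freeness [FG]. To my knowledge, the decidability of AT$(G)$ had not been settled for any $\mathbb Q$-simple group of $\mathbb Q$-rank at least $2$.

### New results

A subgroup of $\Gamma$ is *profinitely dense* if it maps onto every finite quotient of $\Gamma$. Let $\mathcal H\subset\mathbb N$ be the halting set.

**Theorem A.** *Let $\Gamma$ be one of the following groups.*

* **(a)** *An arithmetic subgroup of a connected $\mathbb Q$-group $G$ such that $G/\mathrm{Rad}(G)$ has an almost $\mathbb Q$-simple factor of $\mathbb Q$-rank at least $3$.*
* **(b)** *The group $\mathrm{SO}(Q,\mathcal O_K)$, where $Q$ is a nondegenerate quadratic form over a totally real number field $K$, of signature $(p,q)$ at one real place and definite at the others, with $p,q\ge2$ and $p+q\ge6$.*

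*Then there are a finite set $\Sigma\subset\Gamma$ and a computable sequence $g_1,g_2,\dots$ in $\Gamma$ such that the groups $H_j=\langle\Sigma,g_j\rangle$ have the following properties.*

1. *Every $H_j$ is profinitely dense in $\Gamma$, and has the same Zariski closure as $\Gamma$.*
2. *If $j\in\mathcal H$, then $H_j=\Gamma$.*
3. *If $j\notin\mathcal H$, then $H_j$ has infinite index in $\Gamma$.*

*In particular, no algorithm decides whether a finite subset of $\Gamma$ generates $\Gamma$, or whether it generates a subgroup of finite index. In case (a), AT$(G)$ is undecidable.*

Case (a) includes $\mathrm{SL}_n(\mathbb Z)$ for each $n\ge4$, $\mathrm{Sp}_{2g}(\mathbb Z)$ for each $g\ge3$, and their analogues over all rings of integers. Case (b) includes groups of $\mathbb Q$-rank $2$ and, when $K\neq\mathbb Q$, cocompact lattices.

A subgroup is *thin* if it is Zariski dense and of infinite index. By Theorem A, the finite subsets of $\mathrm{SL}_4(\mathbb Z)$ that generate thin groups are not recursively enumerable. So no mechanically checkable kind of certificate can establish thinness in all cases.

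The second theorem extends the positive result of [GDF], which is the case $G'=1$ and is used in the proof.

**Theorem B.**

1. *Let $\pi:G\to G'$ be a surjective $\mathbb Q$-homomorphism with solvable kernel $R$. Then AT$(G)$ is decidable if and only if AT$(G')$ is. For fixed $G'$ with AT$(G')$ decidable, one algorithm works for all such $G$, given $\pi$ and the Lie algebra of $R$.*
2. *AT$(G)$ is decidable if the real Lie algebra of $G/\mathrm{Rad}(G)$ is the direct sum of a compact Lie algebra and one of $0$, $\mathfrak{sl}_2(\mathbb R)$, $\mathfrak{sl}_2(\mathbb C)$.*

The two theorems immediately give the following.

**Corollary C.** *Let $G$ be a connected $\mathbb Q$-group such that $G/\mathrm{Rad}(G)$ is $\mathbb Q$-split and almost simple of rank $r\ne2$. Then AT$(G)$ is decidable if and only if $r=1$.*

The split groups of rank two, of types $\mathrm{SL}_3$, $\mathrm{Sp}_4$ and $G_2$, remain open.

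### Method

We find a subgroup $A\cong F_2\times F_2$ of $\Gamma$ and two free subgroups $P,P'$. Each of $P,P'$ plays ping-pong with $A$, using *the same two sets*, and yet $\langle P,P'\rangle=\Gamma$. For $M\le A$ and $u\in A$, it follows that
$$\langle M,P,uP'u^{-1}\rangle=\Gamma\iff u\in M.$$
This turns the membership problem of $A$ into the generation problem of $\Gamma$ (§2). Sections 3 and 4 reduce the existence of $A,P,P'$ to a lower bound for one polynomial in two variables. Sections 5 and 6 prove that bound, and §7 proves Theorem B.

Several ingredients are classical. Projective ping-pong is due to Tits [Ti]. Its use to produce profinitely dense subgroups of infinite index goes back to Margulis and Soifer [MS]. Profinitely dense fibre products are due to Platonov and Tavgen' [PT]. The recurrence argument in §3 is Selberg's "property (S)"; see [Ra, Ch. V].

We use the following standard facts [PR, Ch. 4]. Arithmetic groups are finitely presented. In a semisimple group they are lattices. A surjective $\mathbb Q$-homomorphism maps arithmetic subgroups to arithmetic subgroups.

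## 2. From membership to generation

**Definition.** A *double ping-pong system* for a group $\Gamma$ consists of

* a subgroup $A\cong F_2\times F_2$,
* finitely generated subgroups $P,P'$ with $\langle P,P'\rangle=\Gamma$, and
* disjoint nonempty subsets $\Omega_0,\Omega_1$ of a $\Gamma$-set,

such that
$$a\Omega_0\subset\Omega_1\quad(a\in A\setminus\{1\}),\qquad p\Omega_1\subset\Omega_0\quad(p\in (P\cup P')\setminus\{1\}).$$

**Lemma 2.1.** *Given such a system, let $M\le A$ and $u\in A\setminus M$. Then $H=\langle M,P,uP'u^{-1}\rangle$ satisfies $H\cap A=M$. In particular $u\notin H$.*

*Proof.* Let $h\in H\setminus M$. Represent $h$ by a reduced word in the abstract free product $M*P*uP'u^{-1}$. At least one syllable is not from $M$. Collecting the elements of $A$ gives
$$h=b_0p_1b_1\cdots b_{k-1}p_kb_k,\qquad k\ge1,$$
with $b_i\in A$ and $p_i\in(P\cup P')\setminus\{1\}$.

Let $0<i<k$. If $p_i$ and $p_{i+1}$ come from the same free factor, then $b_i$ is $m$ or $u^{-1}mu$ with $m\in M\setminus\{1\}$. Otherwise $b_i$ is $mu$ or $u^{-1}m$ with $m\in M$. Since $u\notin M$, we have $b_i\ne1$ in all cases. Hence $b=p_1b_1\cdots b_{k-1}p_k$ maps $\Omega_1$ into $\Omega_0$.

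Suppose that $h\in A$, so that $b\in A$. Choose $b'\in A\setminus\{1,b^{-1}\}$. Then $bb'\Omega_0\subset b\Omega_1\subset\Omega_0$. Also $bb'\Omega_0\subset\Omega_1$, since $bb'\in A\setminus\{1\}$. This is a contradiction. ∎

**Proposition 2.2.** *If $\Gamma\le\mathrm{GL}_n(\mathbb Q)$ has a double ping-pong system, then the conclusion of Theorem A holds for $\Gamma$.*

*Proof.* By the Novikov–Boone construction [Ro, Ch. 12], there are a finitely presented group and a computable sequence of words whose $j$th term is trivial in the group exactly when $j\in\mathcal H$. Every finitely presented group embeds in a finitely presented group with no nontrivial finite quotients [Br]. So we may fix a finitely presented group $D=\langle Y\mid \mathcal R\rangle$ with no nontrivial finite quotients, and a computable sequence $w_j$ in the free group $F_0=F(Y)$, such that
$$w_j=1\text{ in }D\iff j\in\mathcal H .$$

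Put $F=F_0*\langle t\rangle$ and fix an embedding $F\times F\le A$. Mihailova's fibre product
$$M=\{(f,f')\in F_0\times F_0: f=f'\text{ in }D\}$$
is generated by the elements $(y,y)$ for $y\in Y$ and $(r,1)$ for $r\in\mathcal R$. Set
$$u=(t,1),\qquad a_j=(w_j,1),\qquad g_j=ua_j .$$
Let $\Sigma$ be a finite generating set of $\langle M,P,uP'u^{-1}\rangle$. The $g_j$ are computable words in finitely many fixed matrices.

If $j\in\mathcal H$, then $a_j\in M$, so $u\in H_j$. Thus $H_j$ contains $P$ and $P'$, and $H_j=\Gamma$.

Suppose that $j\notin\mathcal H$, and put $M_j=\langle M,g_j\rangle\le A$. Consider the retraction $F\times F\to F_0\times F_0$ given by $t\mapsto w_j^{-1}$ in each coordinate. It kills $g_j$, so it maps $M_j$ onto $M$. It maps $u$ to $a_j^{-1}\notin M$. Hence $u\notin M_j$. Lemma 2.1, applied to $M_j$, gives $H_j\ne\Gamma$.

Now let $j$ be arbitrary, and let bars denote images in a finite quotient of $\Gamma$. Put $N=\ker(F_0\to D)$. The group $\overline{F_0\times1}/\overline{N\times1}$ is a finite quotient of $D$, so it is trivial. Since $N\times1\le M$, we get $\bar a_j\in\overline M$. Therefore $\bar u\in\overline{H_j}$ and $\overline{H_j}=\overline\Gamma$. So $H_j$ is profinitely dense.

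A proper subgroup of finite index does not map onto the quotient by its normal core. Hence $H_j$ has infinite index when $j\notin\mathcal H$.

Finally, $\Gamma$ is finitely generated, so it can be reduced modulo all large primes, and $H_j$ has the same reductions. If a rational polynomial vanishes on $H_j$, its value at any $\gamma\in\Gamma$ is therefore zero modulo all large primes, and so is zero. Thus the Zariski closures agree. ∎

The proposition needs only the *existence* of the system. The finitely many matrices involved are constants of the reduction, so nothing in §§3–6 has to be effective.

## 3. Constructing a double ping-pong system

In §§3–4, let $\mathcal G$ be the group of real points of a Zariski-connected real algebraic group, and let $\Gamma\le\mathcal G$ be a finitely generated lattice. By Zariski-connectedness, a nonzero regular function on $\mathcal G^k$ is nonzero on a set that is open and dense in the real topology.

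Let $V$ be a real algebraic representation of $\mathcal G$ preserving a nondegenerate symmetric bilinear form $B$. Fix a Euclidean norm on $V$, and write $\|g\|$ for the operator norm of $g$ on $V$. For $w,w'\in V$ define $R_{w,w'}\in\mathrm{End}(V)$ by
$$R_{w,w'}(z)=B(w',z)\,w .$$
Its $B$-adjoint is $R_{w',w}$. Fix $v\in V$ with $B(v,v)=0$, and put $X=\mathbb R^\times\mathcal Gv$. Consider two hypotheses.

* **(H1)** There are $v'\in X$ with $B(v,v')\ne0$, an element $g\in\mathcal G$, and scalars $c_k$ such that $c_kg^k\to R_{v,v'}$ in $\mathrm{End}(V)$.
* **(H2)** There are a subgroup $A\cong F_2\times F_2$ of $\Gamma$, a vector $w_0\in X$, and $c>0$ such that $|B(w_0,aw_0)|\ge c\|a\|$ for all $a\in A\setminus\{1\}$.

**Lemma 3.1.** *Assume (H1). The closure $\mathcal S$ in $\mathrm{End}(V)$ of the set of scalar multiples of elements of $\Gamma$ contains $R_{w,w'}$ for all $w,w'\in X$.*

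*Proof.* Let $h\in\mathcal G$, and let $O$ be a compact symmetric neighbourhood of $1$ in $\mathcal G$. Apply Poincaré recurrence to translation by $hgh^{-1}$ on $\mathcal G/\Gamma$ and to the image of $O$. It shows that $O\,hg^kh^{-1}O$ meets $\Gamma$ for infinitely many $k$. Passing to a subsequence gives $oR_{hv,hv'}o'\in\mathcal S$ for some $o,o'\in O$. Shrinking $O$ gives $R_{hv,hv'}\in\mathcal S$.

The set $\mathcal S$ is closed under products and scalar multiples, and
$$R_{hv,hv'}R_{h'v,h'v'}=B(hv',h'v)\,R_{hv,h'v'} .$$
The scalar is a regular function of $(h,h')$, nonzero at $(1,1)$. Hence $R_{hv,h'v'}\in\mathcal S$ for a dense set of pairs $(h,h')$, and so for all pairs. ∎

**Proposition 3.2.** *If (H1) and (H2) hold, then $\Gamma$ has a double ping-pong system.*

*Proof.* By (H2) and bilinearity, $w_0$ has a bounded open neighbourhood $U\subset V\setminus\{0\}$ such that
$$|B(w,az)|\ge \tfrac c2\|a\|\qquad(w,z\in U,\ a\in A\setminus\{1\}).\tag{1}$$

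*The vectors.* Let $s_1,\dots,s_r$ generate $\Gamma$. Choose a list $W$ of $2r$ vectors $w_1^\pm,\dots,w_r^\pm\in U\cap\mathcal Gw_0$ such that

* $B(w,w')\ne0$ for any two different members $w,w'$ of the list;
* $B(w_i^-,s_iw_i^+)\ne0$ for every $i$.

To see that this is possible, write $w_i^\pm=h_i^\pm w_0$. Each condition says that a regular function of $(h_i^\pm)\in\mathcal G^{2r}$ does not vanish. None of these functions is identically zero, since $B(v,v')\ne0$. So all the conditions hold at some points arbitrarily close to the identity.

*The sets.* For $\delta>0$ and $w\in W$, consider the compact set
$$C_w=\{[z]\in\mathbb P(V):|B(w,z)|\ge\delta\|z\|\}.$$
Choose $\delta\le c/(2\sup_{z\in U}\|z\|)$ so small that $[w']$ is interior to $C_w$ for all $w'\in W\setminus\{w\}$. Since $B(w,w)=0$, we have $[w]\notin C_w$. So each $[w]$ has a neighbourhood $D_w$, contained in the image of $U$, such that
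$$D_w\cap C_w=\varnothing,\qquad D_w\subset C_{w'}\quad(w'\ne w).$$
Put
$$\Omega_0=\bigcup_{w\in W}D_w,\qquad\Omega_1=\bigcap_{w\in W}C_w .$$
These sets are disjoint. For $z\in U$, $w\in W$ and $a\in A\setminus\{1\}$, inequality (1) gives $|B(w,az)|\ge\delta\|az\|$. Thus $a\Omega_0\subset\Omega_1$, and in particular $\Omega_1\neq\varnothing$.

*The groups.* By Lemma 3.1, for each $i$ there is a sequence $x_{i,k}\in\Gamma$ converging projectively to $R_i=R_{w_i^+,w_i^-}$. Since
$$R_is_iR_i=B(w_i^-,s_iw_i^+)R_i\neq0,$$
the sequence $y_{i,k}=x_{i,k}s_ix_{i,k}$ has the same projective limit. Inverses in $\mathcal G$ are $B$-adjoints, so the inverses of both sequences converge projectively to $R_{w_i^-,w_i^+}$.

The induced maps of $\mathbb P(V)$ converge uniformly on compact sets that avoid the kernel of the limit. Hence, for large $k$, the elements $x_i=x_{i,k}$ and $y_i=y_{i,k}$ satisfy
$$x_i^{\pm1}C_{w_i^\mp}\subset D_{w_i^\pm},\qquad y_i^{\pm1}C_{w_i^\mp}\subset D_{w_i^\pm}.$$
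By induction on length, a reduced word in the $x_i$ with leftmost letter $x_i^{\pm1}$ maps $\Omega_1$ into $D_{w_i^\pm}$. The same holds for reduced words in the $y_i$.

Take $P=\langle x_1,\dots,x_r\rangle$ and $P'=\langle y_1,\dots,y_r\rangle$. Every nontrivial element of either group maps $\Omega_1$ into $\Omega_0$. Finally $s_i=x_i^{-1}y_ix_i^{-1}$, so $\langle P,P'\rangle=\Gamma$. ∎

## 4. A polynomial criterion for (H2)

Write
$$n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad n^+(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a_s=\begin{pmatrix}e^s&0\\0&e^{-s}\end{pmatrix}.$$
Let $\mathcal T$ be the set of pairs $(x,y)\in\mathbb R^2\setminus\{(0,0)\}$ in which each coordinate is either $0$ or of absolute value at least $10$. Consider the following hypothesis.

* **(H3)** There are a continuous homomorphism $\varphi:\mathrm{SL}_2(\mathbb R)^2\to\mathcal G$ with finite kernel, lattices $\Lambda_1,\Lambda_2\le \mathrm{SL}_2(\mathbb R)$ with $\varphi(\Lambda_1\times\Lambda_2)\le\Gamma$, a vector $w\in X$, and $c>0$, such that $\nu(x,y)=\varphi(n(x),n(y))$ satisfies
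$$|B(w,\nu(x,y)w)|\ge c\,\|\nu(x,y)\|\qquad\text{for all }(x,y)\in\mathcal T .$$

**Lemma 4.1.** *Let $\Lambda\le\mathrm{SL}_2(\mathbb R)$ be a lattice and let $\delta>0$. There are a free subgroup $E\le\Lambda$ of rank two and $h\in\mathrm{SL}_2(\mathbb R)$ such that every nontrivial element of $hEh^{-1}$ has the form*
$$n^+(\alpha)\,n(x)\,n^+(\beta),\qquad|\alpha|,|\beta|\le\delta,\quad|x|\ge10 .$$

*Proof.* Large powers of two hyperbolic elements of $\Lambda$ with disjoint fixed sets generate a Schottky group $E$. After conjugation, we may assume that its four ping-pong intervals lie in $[-1,1]\subset\mathbb R\cup\{\infty\}$. Then every nontrivial $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in E$ maps both $\infty$ and $2$ into $[-1,1]$.

Considering $\gamma(\infty)$ and $\gamma^{-1}(\infty)$ gives $c\ne0$, $|a/c|\le1$ and $|d/c|\le1$. Moreover
$$2\ge\gamma(\infty)-\gamma(2)=\frac1{c^2(2+d/c)}\ge\frac1{3c^2},$$
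so $|c|\ge1/3$. We have
$$\gamma=n^+\!\Big(\frac{a-1}c\Big)\,n(c)\,n^+\!\Big(\frac{d-1}c\Big),$$
and the two outer parameters have absolute value at most $4$. Conjugation by $a_{-s}$ multiplies them by $e^{-2s}$ and multiplies $c$ by $e^{2s}$. Take $s$ large. ∎

**Proposition 4.2.** *(H3) implies (H2).*

*Proof.* Apply Lemma 4.1 to $\Lambda_1$ and $\Lambda_2$, obtaining $E_i$ and $h_i$. Put $A=\varphi(E_1\times E_2)$ and $h=\varphi(h_1,h_2)$. As $\ker\varphi$ is finite and $E_1\times E_2$ is torsion-free, $A\cong F_2\times F_2$.

For $a\in A\setminus\{1\}$ we have $hah^{-1}=o\,\nu(x,y)\,o'$ with $(x,y)\in\mathcal T$. Here $o,o'$ tend to $1$ as $\delta\to0$, uniformly in $a$. A trivial coordinate of $a$ corresponds to taking all three of its parameters to be $0$. For small enough $\delta$, therefore,
$$|B(w,hah^{-1}w)|\ge|B(w,\nu(x,y)w)|-\tfrac c2\|\nu(x,y)\|\ge\tfrac c2\|\nu(x,y)\|.$$
Fix such a $\delta$. Then $\|a\|$ is at most a constant multiple of $\|\nu(x,y)\|$. So (H2) holds with $w_0=h^{-1}w$. ∎

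Below, $\lesssim$ denotes inequality up to a positive constant independent of $x,y$, and $\hat x=1+|x|$. The singular value decomposition writes $n(x)\in \mathrm{SO}(2)\,a_s\,\mathrm{SO}(2)$ with $1\le e^s\le\hat x$. Let $t$ be defined in the same way from $y$. The elements $\varphi(a_s,a_t)$ are simultaneously diagonalizable on $V$, so
$$\|\nu(x,y)\|\lesssim\text{the largest eigenvalue of }\varphi(a_s,a_t)\text{ on }V.\tag{2}$$

We also fix coordinates for two representations of $\mathrm{SL}_2$. On $\mathbb R^2$ take the standard basis $e_0,e_1$ and the alternating form with $\omega_0(e_0,e_1)=1$. On $\mathrm{Sym}^2\mathbb R^2$ take the basis $f_0=e_0^2$, $f_1=2e_0e_1$, $f_2=2e_1^2$. Then
$$n(y)f_0=f_0+yf_1+\tfrac12y^2f_2,\qquad n(y)f_1=f_1+yf_2,\qquad n(y)f_2=f_2 .$$
Let $q_0$ be the invariant symmetric form with $q_0(f_0,f_2)=1$, $q_0(f_1,f_1)=-1$, and all other pairings of basis vectors zero. Thus
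$$\big(\omega_0(e_i,n(x)e_j)\big)=\begin{pmatrix}x&1\\-1&0\end{pmatrix},\qquad
\big(q_0(f_i,n(y)f_j)\big)=\begin{pmatrix}y^2/2&y&1\\-y&-1&0\\1&0&0\end{pmatrix}.\tag{3}$$

## 5. Proof of Theorem A(a)

### 5.1. Reduction to a simple group

There is a surjective $\mathbb Q$-homomorphism $\pi$ from $G$ to an adjoint $\mathbb Q$-simple group of $\mathbb Q$-rank at least $3$. The group $\pi(\Gamma)$ is arithmetic. The group $\Gamma\cap\ker\pi$ is arithmetic in $\ker\pi$, so it is finitely generated.

Suppose the theorem holds for $\pi(\Gamma)$. Lift $\Sigma$ and the $g_j$ to $\Gamma$, which can be done computably by a search, and add generators of $\Gamma\cap\ker\pi$ to $\Sigma$. The resulting groups are the full preimages of the $H_j$ in $\Gamma$. They have the same indices and are profinitely dense. The assertion on Zariski closures follows as in Proposition 2.2.

We may therefore assume that $G$ is $\mathbb Q$-simple. Put $\mathcal G=G_{\mathbb R}$, with Lie algebra $\mathfrak g$. By Propositions 2.2, 3.2 and 4.2, it suffices to verify (H1) and (H3) in some representation.

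### 5.2. A split subgroup of rank three

Let $S$ be a maximal $\mathbb Q$-split torus of $G$. The relative root system $\Phi_{\mathbb Q}$ is irreducible of rank $r\ge3$. Let $\Phi$ be the set of roots $\alpha\in\Phi_{\mathbb Q}$ with $2\alpha\notin\Phi_{\mathbb Q}$. By Borel–Tits [BT, Théorème 7.2], $G$ contains a connected split reductive $\mathbb Q$-subgroup with maximal torus $S$ and root system $\Phi$. There are two cases.

**Case I: $\Phi$ is not of type $C_r$.** Then $\Phi_{\mathbb Q}=\Phi$, and $\Phi$ has a closed subsystem of type $A_3$ consisting of long roots. In the simply laced types, take a subdiagram. In types $B_r$ and $F_4$, take $\{\pm\epsilon_i\pm\epsilon_j: i<j\le3\}$. Put
$$L=\mathrm{SL}_4,\qquad\lambda(\tau)=\mathrm{diag}(\tau,1,1,\tau^{-1}).$$

**Case II: $\Phi$ is of type $C_r$.** Then $\Phi_{\mathbb Q}$ has type $C_r$ or $BC_r$. Take the $C_3$ subsystem of $\Phi$ on the coordinates $\epsilon_1,\epsilon_2,\epsilon_3$. Let $\omega$ be an alternating form that is antidiagonal in the standard basis $b_1,\dots,b_6$, and put
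$$L=\mathrm{Sp}(\omega)=\mathrm{Sp}_6,\qquad\lambda(\tau)=\mathrm{diag}(\tau,\tau,1,1,\tau^{-1},\tau^{-1}).$$

In each case the subsystem gives a $\mathbb Q$-homomorphism $\psi:L\to G$ with finite kernel. It maps the diagonal torus $T$ of $L$ into $S$, and the coroots of $L$ to those of the subsystem. We let $L$ act on representations of $G$ through $\psi$.

### 5.3. The representation and (H1)

The cocharacter $\lambda$ gives a grading $\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$.

* In Case I, $\lambda$ is the coroot of a long root $\theta$, and $\mathfrak g_2$ is the root space of $\theta$.
* In Case II, $\mathfrak g_2$ is the sum of the root spaces of $2\epsilon_1$, $\epsilon_1+\epsilon_2$ and $2\epsilon_2$.

Let $m=\dim\mathfrak g_2$, and let $v$ span the line $\bigwedge^m\mathfrak g_2\subset\bigwedge^m\mathfrak g$. This line is the whole weight space of $\lambda$ for its largest weight $2m$. Let $V$ be the span of $\mathcal Gv$, and let $B$ be the form induced by the Killing form.

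Let $\sigma\in L_{\mathbb R}$ represent the longest Weyl element. It inverts $\lambda$, so $v'=\sigma v$ spans $\bigwedge^m\mathfrak g_{-2}$. Hence $B(v,v)=0$ and $B(v,v')\ne0$.

In any decomposition of $V$ into irreducible summands, the one-dimensional weight space $\mathbb Rv$ lies in one summand. So $V$ is irreducible, and the nonzero invariant form $B$ is nondegenerate on $V$. Finally, $2^{-2mk}\lambda(2)^k$ converges to the projection onto the top weight space, which is $R_{v,v'}/B(v,v')$. This proves (H1).

### 5.4. A matrix coefficient

For $l\in L_{\mathbb R}$ put
$$\Delta(l)=l_{41}\,(l^{-1})_{41}\quad\text{(Case I)},\qquad
\Delta(l)=\det\big(\omega(b_i,lb_j)\big)_{i,j\le2}\quad\text{(Case II)}.$$
We claim that, for some constant $\kappa\ne0$,
$$B(v,lv)=\kappa\,\Delta(l)^m .\tag{4}$$

The upper unitriangular subgroup $N$ of $L$ preserves $\mathfrak g_2$ and acts unipotently on it, so it fixes $v$. The $S$-weight $\chi$ of $v$ is $m\theta$ in Case I. It is $m(\epsilon_1+\epsilon_2)$ in Case II, because the root spaces of $2\epsilon_1$ and $2\epsilon_2$ have the same dimension. Thus $d=\mathrm{diag}(d_i)\in T$ multiplies $v$ by $\chi(d)=(d_1/d_4)^m$ or $(d_1d_2)^m$, respectively.

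It follows that both $B(v,lv)$ and $\Delta(l)^m$ are regular functions $f$ of $l$ satisfying
$$f(n\,l\,d\,n')=\chi(d)f(l)\qquad(n,n'\in N,\ d\in T).$$
Both are nonzero at $\sigma$. The big Bruhat cell $N\sigma TN$ is Zariski dense in $L$, so (4) follows.

### 5.5. Verification of (H3)

Define $\iota:\mathrm{SL}_2\times\mathrm{SL}_2\to L$ by the action on $\mathbb Q^2\otimes\mathbb Q^2$ in Case I. In Case II use the action on $\mathbb Q^2\otimes\mathrm{Sym}^2\mathbb Q^2$, with $\omega=\omega_0\otimes q_0$. Identify these spaces with the standard module of $L$ using bases of weight vectors, so that $\iota$ maps pairs of diagonal matrices into $T$.

The map $\varphi=\psi\circ\iota$ is defined over $\mathbb Q$ and has finite kernel. Hence $\varphi(\Lambda\times\Lambda)\le\Gamma$ for some finite index subgroup $\Lambda$ of $\mathrm{SL}_2(\mathbb Z)$.

We shall take $w=l_0v$ with $l_0\in L_{\mathbb R}$. By (4),
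$$B(w,\nu(x,y)w)=\kappa\,J(x,y)^m,\qquad J(x,y)=\Delta\big(l_0^{-1}\,\iota(n(x),n(y))\,l_0\big).\tag{5}$$
For $s,t\ge0$, let $Z$ be the logarithm of $\varphi(a_s,a_t)$ in the Lie algebra of $S$.

**Case I.** We have $\iota(a_s,a_t)=\mathrm{diag}(e^{s+t},e^{s-t},e^{t-s},e^{-s-t})$. So
$$Z=(s+t)\theta^\vee+(s-t)\beta^\vee,$$
where $\beta$ is a long root orthogonal to $\theta$. Any root other than $\pm\theta,\pm\beta$ takes values in $\{0,\pm1\}$ on both coroots. Hence $|\alpha(Z)|\le2(s+t)$ for every root $\alpha$. By (2),
$$\|\nu(x,y)\|\lesssim(\hat x^2\hat y^2)^m .$$

Let $z=e_0\otimes e_0$. Let $\xi$ be the linear form that is $0$ on $z$ and $1$ on the other three vectors $e_i\otimes e_j$. Since $\xi(z)=0$, there is $l_0\in\mathrm{SL}_4(\mathbb R)$ with first column $z$ such that $l_0^{-1}$ has last row $\xi$. Then $\Delta(l_0^{-1}ll_0)=\xi(lz)\,\xi(l^{-1}z)$, so
$$J(x,y)=(xy+x+y)(xy-x-y)=x^2y^2-(x+y)^2 .$$

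Let $(x,y)\in\mathcal T$. If $y=0$ then $|J|=x^2$, and if $x=0$ then $|J|=y^2$. Otherwise $|x+y|\le|xy|/5$, so $J\ge\frac{24}{25}x^2y^2$. In all cases $|J|\gtrsim\hat x^2\hat y^2$. With (5), this proves (H3).

**Case II.** Up to order and signs, the coordinates of $Z$ are
$$(s+2t,\ s,\ s-2t,\ 0,\dots,0).$$
The line $\mathbb Rv$ is stabilized by the standard minimal parabolic $\mathbb Q$-subgroup, whose Lie algebra lies in $\mathfrak g_0\oplus\mathfrak g_1\oplus\mathfrak g_2$. By the Poincaré–Birkhoff–Witt theorem, each $S$-weight of $V$ is $\chi$ minus a sum of positive roots.

The set of weights is invariant under the Weyl group. So the largest value of a weight on $Z$ is $\chi(Z^+)$, where $Z^+$ is the dominant conjugate of $Z$. Now
$$\chi(Z^+)=m\big(s+2t+\max(s,|s-2t|)\big)=m\max(2s+2t,\,4t).$$
By (2),
$$\|\nu(x,y)\|\lesssim(\hat x^2\hat y^2+\hat y^4)^m .$$

Put
$$z_1=e_0\otimes f_0,\qquad z_2=e_0\otimes(f_1+f_2)+e_1\otimes f_0 .$$
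From (3),
$$\big(\omega(z_i,\iota(n(x),n(y))z_j)\big)=
\begin{pmatrix}\tfrac12xy^2&x+xy+\tfrac12y^2\\[2pt] x-xy-\tfrac12y^2&-x-2y\end{pmatrix}.$$
This matrix vanishes at $x=y=0$, so $z_1,z_2$ span an isotropic plane. By Witt's theorem there is $l_0\in\mathrm{Sp}_6(\mathbb R)$ with $l_0b_i=z_i$ for $i=1,2$. Taking the determinant gives
$$J(x,y)=\tfrac12x^2y^2+\tfrac14y^4-x^2 .$$

Let $(x,y)\in\mathcal T$. If $y=0$, then $|x|\ge10$ and $|J|=x^2$. Otherwise $|y|\ge10$ and $J\ge\frac14(x^2y^2+y^4)$. In both cases $|J|\gtrsim\hat x^2\hat y^2+\hat y^4$. With (5), this proves (H3), and completes the proof of Theorem A(a). ∎

## 6. Proof of Theorem A(b)

The group $\Gamma$ is a finitely generated lattice in $\mathcal G=\mathrm{SO}(p,q)$. It is a group of rational matrices by restriction of scalars. Again it suffices to verify (H1) and (H3). We write $Q$ also for the associated bilinear form.

Diagonalize $Q$ over $K$. Since $p,q\ge2$ and $p+q\ge6$, we can write $Q=Q_1\perp Q_2\perp Q_3$ over $K$, with $Q_1,Q_2$ ternary and indefinite at the distinguished place. Replacing $Q$ by $-Q$ if necessary, we may identify $Q_1$ with $q_0$ and $Q_2$ with $\eta q_0$ over $\mathbb R$, where $\eta=\pm1$.

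The actions on these two copies of $\mathrm{Sym}^2\mathbb R^2$ define a homomorphism $\varphi:\mathrm{SL}_2(\mathbb R)^2\to\mathcal G$ with finite kernel. For $i=1,2$, the group $\mathrm{SO}(Q_i,\mathcal O_K)$ is a lattice in $\mathrm{SO}(2,1)$. Suitable finite index subgroups $\Lambda_i$ of their preimages in $\mathrm{SL}_2(\mathbb R)$ therefore satisfy $\varphi(\Lambda_1\times\Lambda_2)\le\Gamma$.

Let $V=\bigwedge^2\mathbb R^{p+q}$, with the form $B$ induced by $Q$. Put $f=f_0+2f_1+2f_2$. In the sum of the two ternary spaces take
$$z_1=(f_0,\,2f_0),\qquad z_2=(f,\,-\tfrac\eta2f).$$
From (3),
$$\big(Q(z_i,\nu(x,y)z_j)\big)=
\begin{pmatrix}\tfrac12x^2+2\eta y^2&\tfrac12(x^2-y^2)+2(x-y)\\[2pt]
\tfrac12(x^2-y^2)-2(x-y)&\tfrac12x^2+\tfrac\eta8y^2\end{pmatrix}.\tag{6}$$
Setting $x=y=0$ shows that $z_1,z_2$ span a totally isotropic plane. Put $v=w=z_1\wedge z_2$.

For (H1), choose $z_1',z_2'$ spanning a totally isotropic plane, with $Q(z_i,z_j')=\delta_{ij}$. Put $v'=z_1'\wedge z_2'$, so that $B(v,v')=1$. The map exchanging $z_i$ with $z_i'$ for $i=1,2$, and fixing the orthogonal complement of these four vectors, lies in $\mathcal G$. Hence $v'\in\mathcal Gv$. Let $g$ act by $2$ on the $z_i$, by $1/2$ on the $z_i'$, and trivially on the complement. Then $4^{-k}g^k\to R_{v,v'}$ on $V$.

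For (H3), the eigenvalues of $\varphi(a_s,a_t)$ on $\mathbb R^{p+q}$ are $e^{\pm2s},e^{\pm2t},1,\dots,1$. So $\|\nu(x,y)\|\lesssim\hat x^2\hat y^2$ by (2). Taking the determinant of (6) gives
$$B(w,\nu(x,y)w)=\frac{8+17\eta}{16}\,x^2y^2+4(x-y)^2 .$$
The first coefficient has absolute value at least $9/16$. If $|x|,|y|\ge10$, then $4(x-y)^2\le\frac4{25}x^2y^2$. On the two axes the expression equals $4x^2$ or $4y^2$. Hence its absolute value is $\gtrsim\hat x^2\hat y^2$ on $\mathcal T$, which proves (H3). ∎

## 7. Proof of Theorem B

### A preliminary step

For a finitely generated $H\le\mathrm{GL}_n(\mathbb Q)$, the following are equivalent, by [BBR, Theorem 2.4] and [GDF, Proposition 3.4]:

* all elements of $H$ have integer trace;
* $H$ is conjugate in $\mathrm{GL}_n(\mathbb Q)$ to a subgroup of $\mathrm{GL}_n(\mathbb Z)$;
* $H\cap\mathrm{GL}_n(\mathbb Z)$ has finite index in $H$.

These conditions are decidable: search in parallel for a conjugating matrix and for an element of non-integer trace. If they fail, then $H$ is not arithmetic.

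Suppose they hold for $H\le G_{\mathbb Q}$, and let $\Gamma$ be a finite index subgroup of $G_{\mathbb Z}$ in which we can test membership. Then $H\cap\Gamma$ has finite index in $H$, so we can compute a transversal and Schreier generators. Thus AT$(G)$ reduces to deciding whether a finitely generated subgroup of $\Gamma$ has finite index. Membership in any *fixed* finite index subgroup of $G_{\mathbb Z}$ can be tested using its coset table.

### Part 1

Take $\Gamma=G_{\mathbb Z}\cap\pi^{-1}(G'_{\mathbb Z})$. It has finite index in $G_{\mathbb Z}$, and membership in it is tested by evaluating $\pi$. Moreover $\pi(\Gamma)$ has finite index in $G'_{\mathbb Z}$, and $\Gamma\cap R=R_{\mathbb Z}$. For $H\le\Gamma$,
$$|\Gamma:H|=|\pi(\Gamma):\pi(H)|\cdot|R_{\mathbb Z}:H\cap R|.\tag{7}$$

Suppose that AT$(G')$ is decidable, and let $H=\langle h_1,\dots,h_r\rangle\le\Gamma$. First decide whether $\pi(H)$ is arithmetic. If it is not, then neither is $H$.

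If it is, write the $\pi(h_i)$ as words in the generators of a fixed finite presentation of $G'_{\mathbb Z}$. Coset enumeration and rewriting give a finite presentation of $\pi(H)$ on the generators $\pi(h_i)$ [HEO, Ch. 5]. Evaluating its relators at the $h_i$ gives a finite set $Y$ whose normal closure in $H$ is $H\cap R$.

Let $N_k$ be generated by the conjugates of $Y$ by words of length at most $k$ in the $h_i^{\pm1}$. By Mal'cev's theorem, the solvable group of integer matrices $R_{\mathbb Z}$ is polycyclic. So $N_k=N_{k+1}$ for some $k$. For any such $k$, the group $N_k$ is normal in $H$ and equals $H\cap R$.

We find such a $k$ by searching, in parallel over all $k$, for expressions of the generators of $N_{k+1}$ in those of $N_k$. The algorithm of [GDF, §5] then decides whether $N_k$ is arithmetic in the solvable group $R$. By (7), this decides whether $H$ is arithmetic. The only data about $G$ that we used are $\pi$ and the Lie algebra of $R$.

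Conversely, suppose that AT$(G)$ is decidable. By the preliminary step, it suffices to treat finitely generated subgroups $H'\le\pi(\Gamma)$. Lift their generators to $\Gamma$ by a search, and adjoin a fixed finite generating set of $R_{\mathbb Z}$. By (7), the resulting group is arithmetic exactly when $H'$ is.

### Part 2

By Part 1 we may assume that $\mathrm{Rad}(G)=1$. If $G_{\mathbb R}$ is compact, then $G_{\mathbb Z}$ is finite and the preliminary step suffices. Otherwise $G_{\mathbb Z}$ has a finite index subgroup $\Gamma$ isomorphic to a torsion-free lattice in $\mathrm{PSL}_2(\mathbb R)$ or $\mathrm{PSL}_2(\mathbb C)$.

We use the following known dichotomy. For every finitely generated $H\le\Gamma$, there is a finite index subgroup $\Gamma_0\le\Gamma$ such that either $H$ is a retract of $\Gamma_0$, or $H$ is commensurable with the kernel of an epimorphism $\Gamma_0\to\mathbb Z$. For free and surface groups the first alternative always holds, by work of M. Hall and Scott; see [LR]. For hyperbolic $3$-manifolds of finite volume, the dichotomy follows from the tameness, covering and virtual specialness theorems; see [AFW, Chs. 4–5].

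Hence, if $H$ has infinite index, one of the following exists.

1. A finite index subgroup $\Gamma_0\ge H$ of $\Gamma$, and a homomorphism $\Gamma_0\to\Gamma$ that fixes the generators of $H$ and kills some $\gamma\ne1$.
2. A finite index subgroup $\Gamma_0$ of $\Gamma$, and a nonzero homomorphism $\Gamma_0\to\mathbb Z$ that kills $H\cap\Gamma_0$.

Conversely, either object forces $H$ to have infinite index. This is clear for the second. For the first, finite index would give $\gamma^k\in H$ for some $k\ge1$. This element would be both fixed and killed, which is impossible as $\Gamma$ is torsion-free.

Both kinds of object can be recursively enumerated. Indeed, we can list the finite index subgroups of $\Gamma$ with presentations, compute generators of $H\cap\Gamma_0$, and test equalities of matrices. Run this search in parallel with coset enumeration for $H$ in $\Gamma$. Exactly one of the two processes terminates, and this decides whether the index is finite. ∎

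**Remark.** For every fixed $G$, the preliminary step and coset enumeration show that the positive instances of AT$(G)$ are recursively enumerable. So, for the groups in Theorem A(a), AT$(G)$ is many-one equivalent to the halting problem.
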